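\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Error terms on curves and ranks of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pasten deduced Honda's conjecture for elliptic curves from Lang's conjecture that Vojta's inequality on curves has a logarithmic error term. We deduce Honda's conjecture for abelian varieties of every dimension from a weaker inequality, which involves one place and may depend arbitrarily on the field of definition. Some weakening is necessary, because we disprove Lang's conjecture for curves. It fails on every elliptic curve, and for points of degree at most $2$ on the projective line, even if the constant may depend on all the data. Finally, Lang's inequality with empty divisor on a single curve of genus $4$ would bound the ranks of all elliptic curves over number fields of bounded degree.
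\end{abstract}

\maketitle

\section{Introduction}

The following conjecture goes back to \cite{Honda}.

\begin{conjecture}[Honda]\label{ConjHonda}
If $A$ is an abelian variety over a number field $k$, then the ratio $\rk A(L)/[L:k]$ is bounded as $L$ runs over the finite extensions of $k$.
\end{conjecture}

Pasten \cite{Pasten} related this problem to Lang's prediction that Vojta's inequality for algebraic points holds with an error term $C\log h(x)$ in place of $\epsilon h(x)$. His main result, Theorem 3.2 of \cite{Pasten}, says that Lang's conjecture for an elliptic curve $E$ and its neutral point implies Conjecture \ref{ConjHonda} for $E$. With absolute heights, his bound is $\rk E(L)\le 4C[L:\Q]+3$.

We strengthen this theorem in Section \ref{SecRanks}. Theorem \ref{ThmRanks} treats abelian varieties $A$ of any dimension $g$, and so the whole of Conjecture \ref{ConjHonda}, with the bound
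$$
\rk A(L)\le 2gC\,[L:\Q].
$$
Its hypothesis concerns one ample divisor and one place, Archimedean or not. It allows an exceptional set, and an arbitrary function of the field in place of the discriminant.

This last freedom matters. In Section \ref{SecCounter} we prove unconditionally that \emph{Lang's conjecture for curves is false}, and that the hypothesis of Theorem 3.2 of \cite{Pasten} holds for no elliptic curve. Namely, by Theorem \ref{ThmCounter} there is an absolute $\delta>0$ such that every elliptic curve has infinitely many points of degree at most $48$ over the ground field at which the error term exceeds $(\log h(x))^{1+\delta}$, even when only Archimedean places are counted. On $\Pro^1_\Q$, with the places $2$ and $\infty$, this already happens in degree at most $2$.

The counterexamples need a non-zero divisor. In Section \ref{SecUniform} we use a recent theorem of Buonerba to show that Lang's inequality for the empty divisor on the one curve $u^{12}=z^4(z-1)$ implies uniform boundedness of ranks for \emph{all} elliptic curves over number fields of bounded degree.

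All our rank bounds are conditional. We do not decide Lang's conjecture for the empty divisor, nor his original conjecture on rational points in Roth's theorem.

\section{Logarithmic error terms}\label{SecLang}

Throughout, $k$ is a number field, and curves are smooth, projective and geometrically connected. For a place $w$ of a number field $M$, the absolute value $|\cdot|_w$ extends a standard one on $\Q$, and $n_w$ is the local degree over $\Q$. Heights are absolute and logarithmic. We write $h$ for a height attached to a fixed ample divisor (the usual height on $\Pro^1$), and $K_X$ for a canonical divisor of $X$.

Let $D$ be an effective divisor on a smooth projective variety $X/k$, with Weil functions $\lambda_{D,w}$, and let $S$ be a finite set of places of $k$. For $x\in X(M)$ outside $\supp D$ put
$$
m_S(D,x)=\sum_{w\text{ above }S}\frac{n_w}{[M:\Q]}\,\lambda_{D,w}(x).
$$
We write $m_v$ if $S=\{v\}$, and $m_\infty$ or $m_2$ if $S$ consists of the places above $\infty$ or $2$. These functions are bounded below, and they are additive and functorial in $D$ up to $O(1)$; see \cite{BG,VojtaCIME}.

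The \emph{degree} of an algebraic point $x$ is $[k_x:k]$, where $k_x$ is its field of definition. Put $d(M)=[M:\Q]^{-1}\log|\Disc M|$ and $d(x)=d(k_x)$. Since $d(M)\le d(MM')\le d(M)+d(M')$, a fixed finite extension of $k$ changes $d(x)$ by $O(1)$. The heights, proximity functions and discriminants of \cite{Pasten} are $[k:\Q]$ times ours.

Lang's conjecture appears on p.~222 of \cite{Lang}. For curves, Pasten's Conjecture 2.2 is the following weaker form of it.

\begin{conjecture}[Lang]\label{ConjLang}
Let $D$ be a reduced effective divisor on a curve $X/k$. There is $C>0$ such that, for every $S$ and $r$, all but finitely many points $x$ of degree at most $r$ satisfy
\begin{equation}\label{EqLang}
m_S(D,x)+h_{K_X}(x)<d(x)+C\log^+h(x).
\end{equation}
\end{conjecture}

The analogue in Nevanlinna theory is a theorem of Wong \cite{Wong}. Levin, McKinnon and Winkelmann \cite{LMW} disproved the higher-dimensional version on a rational surface, and the case of curves is stated as open in \cite{Pasten}. The lower bounds for error terms of Stewart and Tijdeman \cite{ST} and of Masser \cite{Masser} concern the stronger inequality with truncated counting functions.

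We will replace \eqref{EqLang} by the following condition. Fix an abelian variety $A/k$, an effective ample divisor $D$ on $A$, and a place $v$ of $k$. Let $r\ge1$ and $C>0$.

\begin{hypothesis}[$H(r,C)$]\label{Hyp}
There are a proper Zariski closed set $Z\subset A$ containing $\supp D$ and a real-valued function $\xi$ on the finite extensions of $k$ such that every $x\notin Z$ of degree at most $r$ satisfies
$$
m_v(D,x)\le \xi(k_x)+C\log^+h(x).
$$
\end{hypothesis}

As $K_A=0$, inequality \eqref{EqLang} on $A$ gives this with $\xi=d$. For elliptic curves, the idea of allowing an arbitrary $\xi$ is from Conjecture 2.3 of \cite{Pasten}, where it is used in a fixed degree.

To pass between curves we use the Chevalley--Weil theorem for ramified covers; see Theorem 5.1.6 of \cite{VojtaThesis}.

\begin{lemma}\label{LemmaCW}
Let $\psi:Y\to X$ be a non-constant morphism of curves over $k$ with ramification divisor $R$, and let $S$ be a finite set of places. For all algebraic points $y\notin\supp R$, with $x=\psi(y)$, we have
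$$
h_{K_Y}(y)-d(y)\ \ge\ h_{K_X}(x)-d(x)+m_S(R,y)-O(1).
$$
\end{lemma}

\begin{proof}
We recall the standard argument. Since $K_Y\sim\psi^*K_X+R$, the claim is that
$$
d(y)-d(x)\le h_R(y)-m_S(R,y)+O(1).
$$
We may enlarge $S$. So assume that it contains the Archimedean places, and that $\psi$ extends to a finite flat morphism of smooth proper curves over the $S$-integers whose ramification divisor is the closure of $R$.

The left side is the normalized logarithmic norm of the different of $k_y/k_x$. Outside $S$, the cover is given \'etale locally by a monic equation $F(u)=0$, the divisor $R$ is given by $F'(u)=0$, and the different divides $F'(u(y))$. These places therefore contribute at most $h_R(y)-m_S(R,y)+O(1)$. The places above $S$ contribute $O(1)$, because $[k_y:k_x]\le\deg\psi$.
\end{proof}

\section{Ranks of abelian varieties}\label{SecRanks}

As in \cite{Pasten}, we use a large Mordell--Weil group to produce points of small height near the origin. The exponent obtained below is the one in Waldschmidt's density conjecture \cite{Waldschmidt}. We write $\dist_w$ for the $w$-adic distance coming from a projective embedding, and $\hat h$ for the N\'eron--Tate height of a symmetric ample divisor.

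\begin{lemma}\label{LemmaBox}
Let $B$ be an $L$-simple abelian variety of dimension $b$ over a number field $L$, with $\rho=\rk B(L)\ge1$. Let $w$ be a place of $L$, and let $V$ be a proper closed subset of $B_{\overline L}$. For every large integer $T$ there is $x\in B(L)\smallsetminus V$ with
$$
\hat h(x)\ll T^2\qquad\text{and}\qquad \dist_w(x,0)\ll T^{-\rho/(bn_w)},
$$
where the implied constants do not depend on $T$.
\end{lemma}

\begin{proof}
The group $B(L_w)$ is a compact analytic manifold of dimension $bn_w$ over $\R$ or $\Q_p$, and its group operations are Lipschitz. It can be covered by $T^\rho$ sets of diameter $O(T^{-\rho/(bn_w)})$. Fix independent points $x_1,\dots,x_\rho\in B(L)$. Two of the $(T+1)^\rho$ points $\sum a_ix_i$ with $0\le a_i\le T$ lie in the same set. Their difference $x'$ has infinite order and satisfies both estimates.

The closed sets $V_J=\bigcap_{|j|\le J}[j]^{-1}V$ decrease with $J$, so they are constant from some $J_0$ on, and $J_0$ does not depend on $T$. If $x'$ belonged to $V_{J_0}$, then $\Z x'$ would lie in $V$. But the Zariski closure of $\Z x'$ is an algebraic subgroup of positive dimension defined over $L$, so it is $B$. Hence $x=jx'\notin V$ for some $|j|\le J_0$, and $x$ satisfies the same estimates.
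\end{proof}

Let $D$ be an effective ample divisor on an abelian variety $A/k$ of dimension $g$. Fix an integer $e$ such that the points of degree at most $e$ are Zariski dense in $\supp D$. Such an $e$ exists: take the preimages of $\Pro^{g-1}(k)$ under a finite surjective $k$-morphism $\supp D\to\Pro^{g-1}$. If $D$ is the neutral point of an elliptic curve, we take $e=1$.

\begin{theorem}\label{ThmRanks}
Let $A$, $D$, $g$, $e$ be as above, and let $v$ be any place of $k$. If $H(er,C)$ holds, then every extension $L/k$ of degree at most $r$ satisfies
$$
\rk A(L)\le 2gC\,[L:\Q].
$$
In particular, if there is $C$ such that $H(r,C)$ holds for all $r$, then Conjecture \ref{ConjHonda} holds for $A$.
\end{theorem}

\begin{proof}
The variety $A_L$ is $L$-isogenous to a product of $L$-simple abelian subvarieties. Ranks and dimensions are additive. So it suffices to prove
\begin{equation}\label{EqSimple}
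\rho\le 2bC\,[L:\Q]
\end{equation}
for an $L$-simple $B\subseteq A_L$ of dimension $b$ and rank $\rho\ge1$.

Let $Z$ and $\xi$ be given by $H(er,C)$. The set $\Omega$ of those $a\in A_{\overline k}$ with $a+B\not\subseteq Z$ is non-empty, open, and stable under translation by $B$. Being ample, $D$ meets every translate of $B$. Hence $\Omega$ meets $\supp D$, and we can fix $a\in\Omega\cap\supp D$ of degree at most $e$. Put $L'=Lk_a$, so that $[L':k]\le er$.

Apply Lemma \ref{LemmaBox} with a place $w\mid v$ of $L$ and with $V=B\cap(Z-a)$. For each large $T$ we get a point $y=a+x\in A(L')\smallsetminus Z$ with $h(y)\ll T^2$. A local equation of $D$ at $a$ vanishes at $a$, so each place $w'\mid w$ of $L'$ satisfies
$$
\lambda_{D,w'}(y)\ge-\log\dist_w(x,0)-O(1)\ge\frac{\rho}{bn_w}\log T-O(1).
$$
The weights $n_{w'}/[L':\Q]$ of these places add up to $n_w/[L:\Q]$. The other places above $v$ contribute at least $-O(1)$. Moreover, $\xi(k_y)$ is bounded, since $L'$ has finitely many subfields. Therefore
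$$
\frac{\rho}{b\,[L:\Q]}\log T-O(1)\le m_v(D,y)\le 2C\log T+O(1).
$$
Letting $T\to\infty$ gives \eqref{EqSimple}.
\end{proof}

A quadratic twist of $A$ becomes isomorphic to $A$ over an extension of degree at most $2$. This gives:

\begin{corollary}
If $H(2e,C)$ holds, then every quadratic twist of $A$ has rank at most $4gC[k:\Q]$ over $k$.
\end{corollary}

\section{Counterexamples on curves}\label{SecCounter}

Let $D_0=[0]+[1]+[\infty]$ on $\Pro^1$. We start from points $\alpha$ for which $\alpha$ and $\alpha-1$ are units away from $2$, and apply a rational map ramified only at $0,1,\infty$. We choose $\alpha$ so that the numerator and the denominator of the map acquire a large common factor.

The map is a Pad\'e approximant of a classical kind, used for the unit equation in \cite{BS}. The gain from common factors in Pad\'e approximation is familiar from \cite{Chudnovsky}. The choice of an exponent divisible by many shifted primes, and the sieve argument in Lemma \ref{LemmaPrimes}, follow ideas of Erd\H{o}s \cite{Erdos35,Erdos56}.

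For a positive integer $\ell$ put
$$
n=2\ell-1,\qquad W=\frac{(3n+1)!}{n!^3},\qquad Q=\frac{(6\ell)!\,\ell!}{(3\ell)!\,(2\ell)!^2}.
$$
Stirling's formula gives
\begin{equation}\label{EqStirling}
\log W=\ell\log 729+O(\log 2\ell),\qquad \log Q=\ell\log108+O(\log2\ell).
\end{equation}
By the binomial theorem and Euler's beta integral,
$$
P(X,Y):=W\int_0^1 s^n(1-s)^n\bigl((1-s)X+sY\bigr)^n\,ds
=\sum_{j=0}^n\binom{n+j}{n}\binom{2n-j}{n}X^{n-j}Y^j.
$$
This is a symmetric form of degree $n$ with positive integer coefficients, and
\begin{equation}\label{EqValues}
P(1,0)=\binom{2n}{n},\qquad P(1,1)=\binom{3n+1}{n},\qquad P(1,0)P(1,1)=\frac{W}{2n+1}.
\end{equation}
Put $G=P(1,2)$, and define three polynomials in $\Z[t]$ by
$$
F_1=t^{2n+1}P(1,1-t),\qquad F_2=(t-1)^{2n+1}P(1,t),\qquad F_3=-P(t,t-1).
$$

\begin{lemma}\label{LemmaPade}
We have $F_1+F_2+F_3=0$. The values $F_i(2)$ and $F_i(-1)$ all lie in $\{0,G,-G\}$, and $(6\ell-1)G=\ell Q$.
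\end{lemma}

\begin{proof}
As $n$ is odd, the substitution $u=a+(b-a)s$ gives
$$
W\int_a^b\bigl((u-a)(u-b)(u-c)\bigr)^n\,du=(b-a)^{2n+1}P(c-a,c-b).
$$
Thus $F_1,F_2,F_3$ are the integrals of $W\bigl(u(u-1)(u-t)\bigr)^n$ from $0$ to $t$, from $t$ to $1$, and from $1$ to $0$. Their sum is $0$.

Since $P$ is symmetric of odd degree, $P(1,-1)=0$. So $(F_1,F_2,F_3)$ equals $(0,G,-G)$ at $t=2$ and $(-G,0,G)$ at $t=-1$. Finally,
\[
G=W\int_0^1s^n(1-s^2)^n\,ds=\frac W2\cdot\frac{(\ell-1)!\,(2\ell-1)!}{(3\ell-1)!}=\frac{\ell Q}{6\ell-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{LemmaPrimes}
There is an absolute constant $\delta\in(0,1/2]$ with the following property. For every large $\ell$ there are an integer $N\ge\ell^2$ with $\log N\ll\ell^{1-\delta}$ and a set $\mathcal P$ of primes $p\ge5$ such that
$$
p\mid G,\quad (p-1)\mid N,\quad (p+1)\mid N\quad\text{for all }p\in\mathcal P,
\qquad
\sum_{p\in\mathcal P}\log p\ge\Bigl(\log108-\frac1{10}\Bigr)\ell .
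$$
\end{lemma}

\begin{proof}
Let $0<\delta\le1/2$ and $T=7\ell$. Define the product over primes
$$
N=\prod_{q\le T^{1-\delta}}q^{\lfloor\log T/\log q\rfloor}.
$$
Chebyshev's estimate gives $\log N\ll T^{1-\delta}$, and the factors $q=2,3$ give $N\ge T^2/6\ge\ell^2$.

Call a prime $p\le6\ell$ \emph{bad} if $p-1$ or $p+1$ does not divide $N$. Then $p=bq\pm1$ with $q>T^{1-\delta}$ prime and $1\le b\le T^\delta$. By the upper bound sieve (Theorem 3.12 of \cite{HR}), for either sign the number of primes $q\le z$ with $bq\pm1$ prime is
$$
\ll\frac{b}{\varphi(b)}\cdot\frac{z}{(\log z)^2},
$$
uniformly for $b\ge1$ and $z\ge2$. We take $z=T/b\ge T^{1/2}$ and use $\sum_{b\le B}1/\varphi(b)\ll1+\log B$. For $\ell$ large in terms of $\delta$, this shows that there are at most $c\delta T/\log T$ bad primes, with $c$ absolute. Fix $\delta$ so that $7c\delta<1/10$.

The exponent of $p$ in $Q$ is $\sum_{i\ge1}\chi(\ell/p^i)$, where
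$$
\chi(s)=\lfloor6s\rfloor+\lfloor s\rfloor-\lfloor3s\rfloor-2\lfloor2s\rfloor.
$$
This function has period $1$, and its values on the intervals $[j/6,(j+1)/6)$ for $j=0,\dots,5$ are $0,1,1,0,0,1$. Hence $Q$ is an integer, and every prime power dividing $Q$ is at most $6\ell$.

Let $\mathcal P$ consist of the prime divisors $p>\sqrt T$ of $Q$ which are not bad and do not divide $6\ell-1$. They divide $Q$ exactly once, and they divide $G$ by Lemma \ref{LemmaPade}. Each omitted prime contributes at most $\log T$ to $\log Q$. So
$$
\sum_{p\in\mathcal P}\log p\ge\log Q-c\delta T-O(\sqrt T\log T),
$$
and \eqref{EqStirling} finishes the proof.
\end{proof}

In the next statement the ground field is $\Q$.

\begin{proposition}\label{PropLine}
Let $(\theta,\eta)$ be either $(2,1)$ or $(2+\sqrt3,\,1/2)$. For every large $\ell$ there is an algebraic number $x\ne0,1$ of degree at most $2[\Q(\theta):\Q]$ such that $\log^+h(x)\ll\ell^{1-\delta}$ and
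\begin{equation}\label{EqLine}
m_\infty(D_0,x)+\eta\,m_2(D_0,x)-2h(x)-d(x)\ge\ell .
\end{equation}
\end{proposition}

\begin{proof}
Take $N$ and $\mathcal P$ from Lemma \ref{LemmaPrimes}. Let $\alpha$ be a solution of
$$
\alpha(\alpha-1)=2\theta^N,
$$
and put $M=\Q(\theta,\alpha)$. The numbers $\alpha$ and $f_i=F_i(\alpha)$ are algebraic integers. We will see that no $f_i$ vanishes, and we set $x=-f_1/f_3$, so that $1-x=-f_2/f_3$.

Put $\|f\|_w=\max_i|f_i|_w$. For a place $v$ of $\Q$, let $\Sigma_v$ denote the sum over the places $w\mid v$ of $M$ with weights $n_w/[M:\Q]$. These weights add up to $1$. With errors independent of $\ell$,
\begin{equation}\label{EqFormulas}
h(x)=\sum_v\Sigma_v\log\|f\|_w+O(1),\qquad
m_v(D_0,x)=\Sigma_v\log\frac{\|f\|_w^3}{|f_1f_2f_3|_w}+O(1).
\end{equation}
Let $a=N+1$ if $\theta=2$, and $a=1$ if $\theta$ is the unit $2+\sqrt3$. Then $|2\theta^N|_w=2^{-a}$ for $w\mid2$, and $\Sigma_\infty\log|2\theta^N|_w=a\log2$. In both cases $(1-\eta)a\le1/2$.

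\smallskip\noindent\emph{Archimedean places.}
Put $\Pi=P(1,1-\alpha)P(1,\alpha)P(\alpha,\alpha-1)$, so that $f_1f_2f_3=-(2\theta^N)^{2n+1}\Pi$. We claim that, for large $\ell$ and every $w\mid\infty$,
\begin{equation}\label{EqClaim}
0<|(2\alpha-1)\Pi|_w\le W\|f\|_w .
\end{equation}
The number $|2\theta^N|_w$ is at least $2^N$ or at most $2^{1-N}$. Hence one of $\alpha$, $1-\alpha$, $1/\alpha$ is $O(2^{-N/2})$ at $w$. The coefficients of $P$ add up to at most $2^{3n+1}$, while $N\ge\ell^2$. So for $\epsilon=O(2^{-N/2})$ we have
$$
P(1,\epsilon)\sim P(1,0)\qquad\text{and}\qquad P(1,1+\epsilon)\sim P(1,1)\qquad(\ell\to\infty).
$$
We combine this with the homogeneity and symmetry of $P$. If $\alpha$ or $1-\alpha$ is small, then $f_3\ne0$ and
$$
|(2\alpha-1)\Pi|_w\sim P(1,0)P(1,1)\,|f_3|_w .
$$
If $1/\alpha$ is small, then $f_1\ne0$ and
$$
|(2\alpha-1)\Pi|_w=\bigl|(2-\alpha^{-1})\,P(1,\alpha^{-1})\,P(1,1-\alpha^{-1})\,f_1\bigr|_w\sim2P(1,0)P(1,1)\,|f_1|_w .
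$$
Now \eqref{EqValues} gives \eqref{EqClaim}. In particular $f_1f_2f_3\ne0$, and
\begin{equation}\label{EqArch}
m_\infty(D_0,x)\ge2\,\Sigma_\infty\log\|f\|_w+\Sigma_\infty\log|2\alpha-1|_w-\log W-(2n+1)a\log2-O(1).
\end{equation}

\smallskip\noindent\emph{The discriminant.}
The different of $M/\Q(\theta)$ divides the non-zero algebraic integer $2\alpha-1$. Thus
\begin{equation}\label{EqDisc}
d(x)\le d(M)\le\Sigma_\infty\log|2\alpha-1|_w+O(1).
\end{equation}

\smallskip\noindent\emph{Places above $2$.}
If $w\mid2$, one of $\alpha$ and $\alpha-1$ is a unit at $w$, and the other has absolute value $2^{-a}$. So $\min_i|f_i|_w\le2^{-(2n+1)a}$, and
$$
\log\frac{\|f\|_w^3}{|f_1f_2f_3|_w}\ge\log\|f\|_w+(2n+1)a\log2 .
$$
Since $\log\|f\|_w\le0$ and $\eta\le2$, we obtain
\begin{equation}\label{EqTwo}
\eta\,m_2(D_0,x)\ge2\,\Sigma_2\log\|f\|_w+\eta(2n+1)a\log2-O(1).
\end{equation}

\smallskip\noindent\emph{Places above odd primes.}
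Here always $\|f\|_w\le1$. Let $p\in\mathcal P$. We have $\theta^p\equiv\theta^{\pm1}$ modulo $p\Z[\theta]$, and $\theta$ is invertible modulo $p$. Both $p-1$ and $p+1$ divide $N$, so $\theta^N\equiv1$. Therefore $p$ divides
$$
(\alpha-2)(\alpha+1)=2(\theta^N-1).
$$
The two factors differ by $3$, and $p\ge5$. So at each $w\mid p$ one of them is a unit and the other has absolute value at most $1/p$. As $p\mid G$, Lemma \ref{LemmaPade} gives $\|f\|_w\le1/p$. Hence
\begin{equation}\label{EqOdd}
\sum_{p\text{ odd}}\Sigma_p\log\|f\|_w\le-\sum_{p\in\mathcal P}\log p .
\end{equation}

\smallskip\noindent\emph{Conclusion.}
By \eqref{EqFormulas} and \eqref{EqArch}--\eqref{EqOdd}, the left side of \eqref{EqLine} is at least
$$
2\sum_{p\in\mathcal P}\log p-\log W-(1-\eta)a(2n+1)\log2-O(1).
$$
We have $(1-\eta)a(2n+1)\le2\ell$. By Lemma \ref{LemmaPrimes} and \eqref{EqStirling}, the last expression is at least
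$$
\Bigl(\log\frac{108^2}{729\cdot4}-\frac15\Bigr)\ell-O(\log\ell)=\Bigl(\log4-\frac15\Bigr)\ell-O(\log\ell),
$$
which exceeds $\ell$ for large $\ell$. Finally, $\log\|f\|_w\le O(nN)$ at the Archimedean places, and $\|f\|_w\le1$ elsewhere. So $h(x)\ll nN$ and $\log^+h(x)\ll\ell^{1-\delta}$.
\end{proof}

\begin{theorem}\label{ThmCounter}
There is an absolute constant $\delta>0$ with the following property. Let $D$ be a reduced effective divisor on a curve $X/k$, and let $S$ be a finite set of places of $k$ containing the Archimedean ones. Assume one of the following:
\begin{itemize}
\item[(i)] $X$ has genus $1$ and $D\ne0$;
\item[(ii)] $S$ contains the places above $2$, and $\psi^{-1}\{0,1,\infty\}\subseteq\supp D$ for some non-constant morphism $\psi:X\to\Pro^1$ over $\overline k$.
\end{itemize}
Then for some $r$ there are infinitely many points $z\notin\supp D$ of degree at most $r$ with
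\begin{equation}\label{EqCounter}
m_S(D,z)+h_{K_X}(z)>d(z)+\bigl(\log^+h(z)\bigr)^{1+\delta}.
\end{equation}
So for these fixed $S$ and $r$, inequality \eqref{EqLang} fails infinitely often for every $C$. One can take $r=48$ if $X$ is an elliptic curve and $D$ is its neutral point, and $r=2$ if $(X,D)=(\Pro^1,D_0)$.
\end{theorem}

\begin{proof}
Let $\delta$ be as in Lemma \ref{LemmaPrimes}. It suffices to find, for each large $\ell$, a point $z$ of bounded degree with
\begin{equation}\label{EqGoal}
m_S(D,z)+h_{K_X}(z)-d(z)\ge\ell-O(1)\qquad\text{and}\qquad\log^+h(z)\ll\ell^{1-\delta}.
\end{equation}
Indeed, there are then infinitely many such points, and \eqref{EqCounter} follows from $(1-\delta)(1+\delta)<1$. Their heights tend to infinity by Northcott's theorem, which gives the assertion about \eqref{EqLang}.

We may replace $k$ by a finite extension, at the cost of multiplying $r$ by its degree. Note also that by \eqref{EqLine} the points $x$ of Proposition \ref{PropLine} avoid any given finite set once $\ell$ is large.

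In case (ii), assume that $\psi$ is defined over $k$. Take $x$ from Proposition \ref{PropLine} with $(\theta,\eta)=(2,1)$, and choose $z$ with $\psi(z)=x$. The ramification divisor $R$ of $\psi$ satisfies $D+R\ge\psi^*D_0$. By Lemma \ref{LemmaCW},
\begin{align*}
m_S(D,z)+h_{K_X}(z)-d(z)&\ge m_S(D+R,z)-2h(x)-d(x)-O(1)\\
&\ge m_S(D_0,x)-2h(x)-d(x)-O(1)\ \ge\ \ell-O(1).
\end{align*}
Since $h(z)\ll h(x)+1$, this proves \eqref{EqGoal}. The degree of $z$ is at most $2\deg\psi$.

In case (i), assume that $X$ is an elliptic curve with neutral point $x_0\in\supp D$ and with rational $2$-torsion. Let $\psi:X\to\Pro^1$ be the quotient by $\pm1$, in a coordinate for which $0,1,\infty$ are branch points. Its ramification divisor is $R=[2]^*x_0$, and $2R\ge\psi^*D_0$.

Take $x$ from Proposition \ref{PropLine} with $(\theta,\eta)=(2+\sqrt3,1/2)$. Choose $y$ with $\psi(y)=x$, and put $z=2y$. Lemma \ref{LemmaCW}, applied to the places above $2$ and $\infty$, gives
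$$
-d(y)\ge m_\infty(R,y)+m_2(R,y)-2h(x)-d(x)-O(1).
$$
Moreover $d(z)\le d(y)$ and $m_\infty(x_0,z)=m_\infty(R,y)+O(1)$. Therefore
\begin{align*}
m_\infty(x_0,z)-d(z)&\ge2m_\infty(R,y)+m_2(R,y)-2h(x)-d(x)-O(1)\\
&\ge m_\infty(D_0,x)+\tfrac12m_2(D_0,x)-2h(x)-d(x)-O(1)\ \ge\ \ell-O(1).
\end{align*}
As $K_X=0$ and $h(z)\ll h(x)+1$, this proves \eqref{EqGoal}. The degree of $z$ is at most $8$. If $x_0$ was rational over the original field, the extension needed for the $2$-torsion has degree at most $6$, which gives $r=48$.
\end{proof}

If $\deg(K_X+D)\le0$, the left side of \eqref{EqLang} is bounded above. Every other case of genus at most $1$ is covered by Theorem \ref{ThmCounter}. Hence:

\begin{corollary}
For a curve $X$ of genus at most $1$, Conjecture \ref{ConjLang} holds for $(X,D)$ if and only if $\deg(K_X+D)\le0$. This remains true if $C$ may depend on $S$ and $r$.
\end{corollary}

The points of case (i) contradict neither Hypothesis \ref{Hyp} nor the weak Conjecture 2.3 of \cite{Pasten}. Indeed, $m_\infty(D_0,x)+m_2(D_0,x)\le3h(x)+O(1)$, so \eqref{EqLine} with $\eta=1/2$ gives $m_\infty(D_0,x)\ge h(x)-O(1)$. Thus $m_\infty(x_0,z)\gg h(z)$ for large $\ell$. By Siegel's approximation theorem, $m_\infty(x_0,z)=o(h(z))$ for points over a fixed number field. So each field contains only finitely many of our points, and a suitable $\xi$ absorbs them.

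\section{The empty divisor and uniform bounds}\label{SecUniform}

Pasten observed that a value of $C$ common to all elliptic curves would bound all their ranks. For the empty divisor, this uniformity can be obtained from a single curve. We use the unramified correspondences of Bogomolov and Tschinkel \cite{BT}, through the following special case of Theorem B in the preprint \cite{Buonerba}. The previous sections do not depend on it.

\begin{theorem}[Buonerba]\label{ThmBuonerba}
Let $E$ be an elliptic curve over a number field $L$, with neutral point $x_0$. There is a non-constant $L$-morphism $f:E\to\Pro^1$, branched only over $0,1,\infty$, which has a simple pole at $x_0$, ramification index $3$ at all points above $0$ and $1$, and index dividing $12$ at all points above $\infty$.
\end{theorem}

Let $U/\Q$ be the curve with affine equation $u^{12}=z^4(z-1)$. The map $z:U\to\Pro^1$ has degree $12$, and its ramification indices above $0,1,\infty$ are $3,12,12$. So $U$ has genus $4$.

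\begin{theorem}\label{ThmUniform}
Let $r\ge1$ and $C>0$. Suppose that all but finitely many $x\in U(\overline\Q)$ of degree at most $12r$ satisfy
\begin{equation}\label{EqU}
h_{K_U}(x)<d(x)+C\log^+h(x).
\end{equation}
Then every elliptic curve $E$ over every number field $L$ of degree at most $r$ satisfies
$$
\rk E(L)\le\tfrac{24}{11}\,C\,[L:\Q].
$$
\end{theorem}

\begin{proof}
Take $f$ from Theorem \ref{ThmBuonerba}, and let $\psi:Y\to E$ be the cover defined by $u^{12}=f^4(f-1)$. The right side has a pole of order $5$ at $x_0$. Hence $Y$ is geometrically connected, and $\psi$ has degree $12$ and is totally ramified above $x_0$. Its ramification divisor therefore satisfies $12R\ge11\psi^*x_0$.

Over each point of $\Pro^1$, the ramification indices of $f$ divide that of $z:U\to\Pro^1$. By Abhyankar's lemma, the map $\phi=(u,f):Y\to U_L$ is \'etale. Thus $K_Y\sim\phi^*K_U$.

Let $x\in E(L)$ lie outside the branch locus of $\psi$, and choose $y$ with $\psi(y)=x$. The point $\phi(y)$ has degree at most $12r$ over $\Q$. Also $d(\phi(y))\le d(y)$ and $h(\phi(y))\ll h(x)+1$. Since $d(x)=d(L)$ is constant, Lemma \ref{LemmaCW} gives, for any fixed place $v$ of $L$,
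$$
h_{K_U}(\phi(y))-d(\phi(y))\ge m_v(R,y)-O(1)\ge\tfrac{11}{12}\,m_v(x_0,x)-O(1).
$$
By \eqref{EqU}, all but finitely many $x\in E(L)$ satisfy $m_v(x_0,x)\le\frac{12}{11}C\log^+h(x)+O(1)$. This is $H(1,12C/11)$ for $(E,x_0)$ over the ground field $L$. Theorem \ref{ThmRanks}, with $g=e=1$, gives the result.
\end{proof}

In view of Theorem \ref{ThmCounter}, we do not offer \eqref{EqU} as evidence for bounded ranks. Theorem \ref{ThmUniform} can equally be read in the other direction: if the ranks of elliptic curves over $\Q$ are unbounded, then Lang's inequality also fails for the empty divisor, at points of degree at most $12$ on $U$.

\end{document}
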